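\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathscr T}
\newcommand{\B}{\mathscr B}
\newcommand{\C}{\mathscr C}
\newcommand{\Hc}{\mathscr H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Enh}{Enh}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Murphy's law for enhancements of triangulated categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any affine scheme $V$ of finite type over a field $k$, we construct a $k$-linear triangulated category whose DG enhancements, up to quasi-equivalence, are in bijection with $V(k)$. We show that no algorithm decides whether a triangulated category has an enhancement, even among Hom-finite categories given by finitely many matrices over $\mathbb F_p(t)$. We also construct a countable triangulated category which has $A_n$-enhancements for all $n$ but no model.
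\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bondal and Kapranov \cite{BK91} proposed to study a triangulated category $\T$, linear over a field $k$, through an \emph{enhancement}. This is a pre-triangulated DG-category $\C$ over $k$ with a $k$-linear exact equivalence $H^0\C\simeq\T$. Let $\Enh(\T)$ be the set of quasi-equivalence classes of DG-categories which enhance $\T$. One would like to know whether this set is empty and, if it is not, what it looks like.

Muro \cite{Mur20} raised both problems for an arbitrary $\T$ and attacked the first one by obstruction theory. He encodes the exact triangles in a Hochschild cohomology class, and three differentials of a spectral sequence measure whether this class comes from a ternary operation $m_3$. If it does, one must go on and extend $m_3$ to an $A_\infty$-structure, one arity at a time.

Enhancements are unique for the derived categories of algebra and geometry \cite{LO10,CNS22}, and for finite triangulated categories over a perfect field when they exist \cite{Mur22}. The first triangulated categories without models are due to Muro, Schwede and Strickland \cite{MSS07}, and the first ones over a field to Rizzardo and Van den Bergh \cite{RVdB20}. Finite examples over a field are now known \cite{DCM26,HL26}, and Zhang \cite{Zha26} has built large examples whose small subcategories are all enhanced. Categories with several enhancements appear in \cite{Kaj13,RVdB19,RSVdB26}. These results show that existence and uniqueness can fail. They do not say which sets of enhancements occur, nor how hard it is to tell whether there is one.

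We prove that enhancements obey a form of Murphy's law, in the spirit of Vakil \cite{Vak06}. Our main result is Theorem \ref{main}: \emph{for any field $k$ and any affine $k$-scheme $V$ of finite type there is a $k$-linear triangulated category $\T$ with}
\[\Enh(\T)\cong V(k).\]
The category $\T$ is finitely generated, and countable if $k$ is. The bijection comes from an $A_\infty$-structure whose operations are affine functions of the point. In particular, over any field, every natural number is the exact number of enhancements of some triangulated category. For $k=\mathbb Q$ the same bijection classifies topological enhancements.

It follows that Muro's obstructions cannot be completed to a decision procedure. We show in Theorem \ref{undecidable} that \emph{the existence of an enhancement is undecidable}, already for Hom-finite categories over $\mathbb F_p(t)$ specified by finitely many matrices. The existence of a topological enhancement is undecidable too (Theorem \ref{topological}). The first three obstructions vanish in all these examples. Moreover, the vanishing of obstructions at every finite stage is not enough: by Theorem \ref{phantom}, \emph{there is a countable triangulated category with $A_n$-enhancements for all $n$ and no model}.

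We obtain our categories by gluing along an $A_\infty$-functor defined only up to a finite arity, whose source is semisimple and has large Hochschild dimension. This idea is due to Rizzardo and Van den Bergh \cite{RVdB20}, and we rely on their gluing theorem for Verdier's axioms. Such a gluing forgets all operations of high arity. The new ingredient is a configuration with two vectors $w,w'$ of forgotten operations, in which the $A_\infty$-equations force a prescribed bilinear function $q(w',w)$ to appear in the differential. There the triangulated category does see it, so enhancements correspond to points in a fibre of $q$. The link between high and low arity is a truncated bar resolution. It is a variant of the detection of Hochschild classes by higher Toda brackets in \cite{RVdB20,Zha26}.

In Section \ref{fields} we compute some Hochschild cohomology groups of skew fields, and in Section \ref{gluing} we recall the gluing construction. Section \ref{bilinear} attaches a triangulated category to a bilinear map. We decide when it has an enhancement in Section \ref{existence} and count its enhancements in Section \ref{counting}. Section \ref{top} deals with topological enhancements, and Section \ref{example} contains the example with no finite obstruction.

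The categories in Theorem \ref{main} are not Hom-finite, and our Hom-finite examples need an imperfect ground field. We do not know whether similar results hold for Hom-finite categories over perfect fields.

\section{Hochschild cohomology of skew fields}\label{fields}

We fix a ground field $k$. Undecorated tensor products are over $k$. Let $D$ be a $k$-algebra which is a skew field, $Z$ its center, and $D^e=D\otimes D^{\mathrm{op}}$. A bimodule is a $D^e$-module, so the two actions of $Z$ on it may differ. We always use the right action to regard a bimodule, or an $\Ext$ group into it, as a $Z$-vector space. An undecorated $\Ext$ is over $D^e$.

Let $B_\bullet\to D$ be the normalized bar resolution, $B_j=D\otimes(D/k)^{\otimes j}\otimes D$. Put $\Omega^0=D$ and let $\Omega^j$ be the image of $B_j\to B_{j-1}$ for $j\geq1$. The projection $B_j\to\Omega^j$ represents a class
\[\tau_j\in\Ext^j(D,\Omega^j).\]
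By dimension shifting, the Yoneda product with $\tau_i$ is an isomorphism
\begin{equation}\label{shift}
\Ext^{j-i}(\Omega^i,\Omega^j)\cong\Ext^j(D,\Omega^j),\qquad 0<i<j.
\end{equation}

\begin{definition}
The skew field $D$ is \emph{admissible} if $\tau_j$ is a $Z$-basis of $\Ext^j(D,\Omega^j)$ for all $j\geq1$.
\end{definition}

\begin{proposition}\label{examples}
The following skew fields are admissible.
\begin{enumerate}
\item The field $F=k(x_i\,;\,i\in\mathbb Z)$ of rational functions.
\item The skew field of fractions of the skew Laurent ring $A=F[\xi^{\pm1};\sigma]$, where $\sigma(x_i)=x_{i+1}$. Its center is $k$.
\item A purely inseparable extension of $k$ of degree $p=\operatorname{char}k$.
\end{enumerate}
In the first two cases $\Ext^{j-1}(D,\Omega^j)=0$ for all $j\geq1$.
\end{proposition}

\begin{proof}
In the first two cases we show that $\Ext^*(D,G)=0$ for any free bimodule $G$. The connecting maps $\Ext^i(D,\Omega^j)\to\Ext^{i+1}(D,\Omega^{j+1})$ are then bijective for all $i\in\mathbb Z$, and they take $\tau_j$ to $\pm\tau_{j+1}$. The claims follow, since $\Ext^0(D,D)=Z$ and $\Ext^{-1}(D,D)=0$.

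(1) The ring $F^e$ is a localization of a polynomial ring, and the elements $x_i\otimes1-1\otimes x_i$, $i\geq1$, form an infinite regular sequence on it, hence on $G$. They annihilate $F$, so $\Ext^*(F,G)=0$.

(2) The Ore localization $D$ is flat over $A$ on both sides and $D\otimes_AD=D$. Hence $\Ext^*(D,G)=\Ext^*_{A^e}(A,G)$. There is a short exact sequence of $A$-bimodules
\[A\otimes_FA\hookrightarrow A\otimes_FA\twoheadrightarrow A,\]
whose first map is $x\otimes y\mapsto x\otimes y-x\xi^{-1}\otimes\xi y$, compare \cite[\S2]{Mur20}. Both $A^e$ and $G$ are free over $F^e$, so
\[\Ext^*_{A^e}(A\otimes_FA,G)=\Ext^*_{F^e}(F,G)=0\]
by (1). In order to find the center, expand an element of $D$ as a skew Laurent series in $\xi$. If it commutes with $F$ then it lies in $F$, because $\sigma$ has infinite order. If it also commutes with $\xi$ then it lies in $F^\sigma=k$.

(3) Here $D^e\cong D[z]/(z^p)$ is self-injective and each $B_j$ is finitely generated and free. The map $\Hom(D,B_0)\to\Hom(D,D)$ is zero, since the socle of $D^e$ lies in $(z)$. Therefore the connecting maps $\Ext^j(D,\Omega^j)\to\Ext^{j+1}(D,\Omega^{j+1})$ are bijective for all $j\geq0$.
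\end{proof}

\section{Gluing along truncated modules}\label{gluing}

Let $S$ be a small $k$-linear category. We write $\mathfrak b$ for the DG-category of bounded complexes of finite sums of representable right $S$-modules, and $\B=H^0\mathfrak b$. Complexes are cohomologically graded. Let $\Lambda=D^{\mathrm{op}}\otimes S$, so that a $\Lambda$-module is a right $S$-module with a commuting left action of $D$.

Given complexes of $\Lambda$-modules $X$ and $Y$, let $\Hc(X,Y)$ be the normalized Hochschild complex of $D$ with coefficients in $\Hom_S(X,Y)$. A cochain $x$ is a sequence of maps
\[x_p\colon(D/k)^{\otimes p}\longrightarrow\Hom_S(X,Y),\qquad p\geq0,\]
and we call $p$ the \emph{arity} of $x_p$. The cup product makes $\Hc$ into a DG-category. If $X$ is bounded above and termwise projective over $S$, then $H^*\Hc(X,Y)=\Ext^*_\Lambda(X,Y)$.

\begin{definition}
For $n\leq\infty$, an \emph{$n$-twisting} of $X$ is an element $x\in\Hc(X,X)$ of degree $1$ such that $dx+x^2$ vanishes in all arities $\leq n$. We write $X_x$ for the complex of $S$-modules obtained by adding $x_0$ to the differential of $X$.
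\end{definition}

An $n$-twisting gives a strictly unital $A_n$-functor from $D$ to complexes of $S$-modules, with value $X_x$. An $\infty$-twisting gives an $A_\infty$-module, hence an object $(X,x)$ of the derived category of $\Lambda$. We refer to \cite{Kel01} for this dictionary and for twisted complexes.

We use two results of Rizzardo and Van den Bergh \cite[Theorems 1.2 and 1.3]{RVdB20}. First, they define pre-triangulated $A_n$-categories and prove that, for $n\geq13$, the $H^0$ of such a category is canonically triangulated. We then speak of an \emph{$A_n$-enhancement}. Second, they prove that the gluing of two pre-triangulated $A_n$-categories along an $A_n$-bimodule, $n\geq14$, is a pre-triangulated $A_{n-1}$-category. Its $H^0$ has a semiorthogonal decomposition into the $H^0$ of the two given categories, with morphisms from the first to the second given by the $H^0$ of the bimodule.

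Let $\mathfrak a$ be the graded category of finite sums of shifts of one object $E$ with endomorphism ring $D$. It is pre-triangulated because $D$ is a skew field. The $A_n$-functor defined by an $n$-twisting extends entrywise to an $A_n$-functor $f$ on $\mathfrak a$. We glue $\mathfrak b$ and $\mathfrak a$ along the $A_n$-bimodule $\Hom_S(-,f(-))$ and obtain the following statement. Here $\T^*(Y,Y')=\bigoplus_i\T(Y,Y'[i])$.

\begin{proposition}\label{glue}
An $n$-twisting $x$ of $X$, $n\geq14$, defines a $k$-linear triangulated category $\T=\T(X,x)$ with the following properties.
\begin{enumerate}
\item It contains $\B$ as a full triangulated subcategory and an object $E$ such that, naturally in $P\in\B$,
\[\T^*(E,E)=D,\qquad\T^*(E,P)=0,\qquad\T^*(P,E)=H^*\Hom_S(P,X_x).\]
\item Any object $Y$ fits in an exact triangle $Y'\to Y\to Y''\to Y'[1]$, where $Y'$ is a finite sum of shifts of $E$ and $Y''\in\B$.
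\item It only depends on $X$ and on the components of $x$ of arity $\leq14$.
\item It has an $A_{n-1}$-enhancement. If $n=\infty$ it has an enhancement $\C(X,x)$.
\end{enumerate}
\end{proposition}

For (3), note that the triangulated category is already defined by the $A_{14}$-truncation of the bimodule. The enhancement $\C(X,x)$ is the pre-triangulated hull of the triangular $A_\infty$-category with diagonal entries $S$ and $D$ and off-diagonal entry $(X,x)$. Up to quasi-equivalence, it only depends on the isomorphism class of $(X,x)$ in the derived category of $\Lambda$.

\begin{lemma}\label{recognition}
Let $\C$ be an enhancement of $\T=\T(X,x)$. There is a complex of $\Lambda$-modules $X'$ such that $\C$ is quasi-equivalent to $\C(X',0)$ and $H^*X'\cong H^*X_x$ as graded $\Lambda$-modules. Moreover,
\[\Ext^*_S(R,X')\cong\Ext_S^*(R,X_x)\]
naturally in the $S$-modules $R$ which belong to $\B$.
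\end{lemma}

\begin{proof}
By Proposition \ref{glue}(2), $\C$ is the pre-triangulated hull of its full DG-subcategory on $E$ and the representables. The morphism complexes from $E$ to the representables are acyclic, so we can replace them with zero. The two diagonal parts have cohomology $D$ and $S$, concentrated in degree $0$, so truncation links them to $D$ and $S$ by zig-zags of quasi-isomorphisms. We obtain $X'$ by transporting the off-diagonal bimodule along these zig-zags.

This yields an exact equivalence $\Phi\colon\T\to\T(X',0)$ which preserves $E$ and is isomorphic to the identity on the full subcategory of representables. It preserves $\B$. It also preserves the cohomology modules of objects of $\B$, since they are computed by mapping representables into shifts. Hence $\Phi R\cong R$ naturally in the modules $R\in\B$, and the last claim follows from Proposition \ref{glue}(1).
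\end{proof}

\section{The triangulated category of a bilinear map}\label{bilinear}

Fix an admissible skew field $D$, integers $a\geq15$ and $m\geq2a$, and a bilinear map of finite-dimensional $Z$-vector spaces
\[q\colon W'\times W\longrightarrow U.\]

Let $\Gamma$ be the $Z$-linear category with objects $0,\dots,m-1$ whose right modules are the cochain complexes concentrated in degrees $0,\dots,m-1$. The simple module at $0$ has the projective resolution
\[Q=\bigl(\Gamma(-,m-1)\to\cdots\to\Gamma(-,1)\to\Gamma(-,0)\bigr),\]
and $\Hom_\Gamma(Q,C)\cong C$ for any such cochain complex $C$. We apply this to the truncated bar complex
\[K=(B_{m-1}\to\cdots\to B_0),\]
placed in degrees $0,\dots,m-1$. It fits in an exact triangle of complexes of bimodules
\begin{equation}\label{triangle}
\Omega^m\longrightarrow K\longrightarrow D[1-m]\longrightarrow\Omega^m[1]
\end{equation}
whose last map is $\pm\tau_m$.

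Let $\Theta$ be the $Z$-linear category with objects $0,1,2$, all with endomorphism ring $Z$, whose other non-zero morphism spaces are
\[\Theta(0,1)=W,\qquad\Theta(1,2)=W',\qquad\Theta(0,2)=U.\]
Composition is given by $q$. We put
\[S=D\otimes_Z\Gamma\otimes_Z\Theta\]
and write $P_{ij}$ for the module represented by the object $(i,j)$. The category $S$ is directed, its endomorphism rings are skew fields, and its longest paths have length $m+1$. Hence it has global dimension $\leq m+1$, and $\B$ is the bounded derived category of finitely generated $S$-modules.

Consider the following complexes of $\Lambda$-modules,
\begin{align*}
M&=D\otimes_ZQ\otimes_Z\Theta(-,0),\\
L&=\Omega^a\otimes_ZQ\otimes_Z\Theta(-,1),\\
N&=K\otimes_Z\Theta(-,2).
\end{align*}
Here $K$ is regarded as a single $\Gamma$-module, so $N$ is concentrated in degree $0$. The complexes $M$ and $L$ are resolutions of $\Lambda$-modules by $S$-projective ones, and we use the same names for these modules.

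We also fix finitely generated $S$-modules $Y_1,\dots,Y_r$, that we call \emph{markers}. They will only be needed in Section \ref{counting}, and $r=0$ is allowed. Put $d_j=4m(2^j-1)$ and
\[X=M\oplus L[a-1]\oplus N[m-2]\oplus\bigoplus_{j=1}^rD\otimes Y_j[-d_j].\]

Let $C(-)$ denote the normalized Hochschild complex of $D$ with coefficients in a complex of bimodules. Writing $\Hom_D$ for right $D$-linear maps, we have
\begin{align*}
\Hc(M,L)&\simeq C(\Omega^a)\otimes_ZW,\\
\Hc(L,N)&\cong C(\Hom_D(\Omega^a,K))\otimes_ZW',\\
\Hc(M,N)&\cong C(K)\otimes_ZU.
\end{align*}
The first quasi-isomorphism is given, from right to left, by tensoring with the identity of $Q$. We now apply \eqref{triangle} and obtain
\begin{equation}\label{groups}
\begin{split}
H^a\Hc(M,L)&=\Ext^a(D,\Omega^a)\otimes_ZW,\\
H^{m-a}\Hc(L,N)&=\Ext^{m-a}(\Omega^a,\Omega^m)\otimes_ZW',\\
H^{m-1}\Hc(M,N)&=\Ext^{m-1}(D,\Omega^m)\otimes_ZU.
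\end{split}
\end{equation}
In the second line, $D[1-m]$ only contributes $\Ext$ groups of negative degree. In the third line we use that the connecting map $Z\to\Ext^m(D,\Omega^m)$ is injective, because $\tau_m\neq0$.

Let $s\in C(K)=\Hom_{D^e}(B_\bullet,K)$ be the cochain of degree $m-1$ given by the graded projection of $B_\bullet$ onto $K$. Its component of arity $0$ is $1\otimes1\in B_0$. Its differential has arity $m$, takes values in $\Omega^m$, and represents $\pm\tau_m$. By admissibility and \eqref{shift}, there are cocycles $\alpha$ and $\beta$, of arities $a$ and $m-a$, which represent bases of $\Ext^a(D,\Omega^a)$ and $\Ext^{m-a}(\Omega^a,\Omega^m)$ and such that $ds+\beta\alpha$ is a coboundary in $C(\Omega^m)$. We modify $s$ in arity $m-1$ so that
\begin{equation}\label{key}
ds+\beta\alpha=0.
\end{equation}
The signs caused by the shifts in $X$ are absorbed in $\beta$.

For any $c\in U$, the element $s\otimes c$ is an $(m-1)$-twisting of $X$, since its square is zero and $ds$ has arity $m$.

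\begin{definition}
We put $\T(q,c)=\T(X,s\otimes c)$.
\end{definition}

Let $w\in W$ and $w'\in W'$, and let $y\in C(\Omega^m)\otimes_ZU$ be a cocycle of arity $m-1$. By \eqref{key},
\[x(w,w',y)=\alpha\otimes w+\beta\otimes w'+s\otimes q(w',w)+y\]
is an $\infty$-twisting of $X$. We write $\C(w,w',y)$ for the associated enhancement. The terms involving $\alpha$, $\beta$ and $y$ have arity $\geq15$, so Proposition \ref{glue}(3) gives
\begin{equation}\label{forget}
H^0\C(w,w',y)=\T(q,q(w',w)).
\end{equation}
Note also that $H^*X_{s\otimes c}=H^*X$ as graded $\Lambda$-modules, for degree reasons.

\begin{proposition}\label{normal}
Any complex of $\Lambda$-modules $X'$ with $H^*X'\cong H^*X$ is isomorphic in the derived category to some $(X,x(w,w',y))$. If $\Ext^{m-1}(D,\Omega^m)=0$ we can take $y=0$. The isomorphism class does not change if we replace $(w,w',y)$ with $(\lambda w,\mu w',\lambda\mu y)$, where $\lambda,\mu\in Z^\times$.
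\end{proposition}

\begin{proof}
The module $D\otimes Y_j$ has projective dimension $\leq m+1$ over $\Lambda$, and the next non-zero cohomology module lies at least $4m$ degrees below it. Hence these modules split off from $X'$.

What remains is an iterated extension of $M$, $L[a-1]$ and $N[m-2]$. It is therefore represented by a twisted complex in $\Hc$, with components
\[x_{LM}\in\Hc^a(M,L),\qquad x_{NL}\in\Hc^{m-a}(L,N),\qquad x_{NM}\in\Hc^{m-1}(M,N).\]
The first two are cocycles, and $dx_{NM}+x_{NL}x_{LM}=0$. Conjugating by triangular automorphisms, we can replace the first two with any cohomologous cocycles. By \eqref{groups} we may thus assume that $x_{LM}=\alpha\otimes w$ and $x_{NL}=\beta\otimes w'$. Then $x_{NM}-s\otimes q(w',w)$ is a cocycle by \eqref{key}. It can also be changed by any coboundary, so the last line of \eqref{groups} provides $y$.

For the final claim, conjugate by the automorphism which multiplies $M$, $L$ and $N$ on the right by $1$, $\lambda$ and $\lambda\mu$, respectively.
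\end{proof}

Although $w$ and $w'$ have been forgotten in \eqref{forget}, the line through $q(w',w)$ has not. Consider the objects $R_j=D\otimes_ZQ\otimes_Z\Theta(-,j)$ of $\B$, $j=0,2$. They are resolutions of $S$-modules, and each $u\in U$ defines a morphism $u\colon R_0\to R_2$.

\begin{lemma}\label{visible}
The map $u^*\colon\Ext^1_S(R_2,X_{s\otimes c})\to\Ext^1_S(R_0,X_{s\otimes c})$ vanishes if and only if $u\in Zc$.
\end{lemma}

\begin{proof}
The markers only contribute to degrees $\geq4m$. There are no maps from $R_2$ to $M$ or $L$, so the source of $u^*$ is $H^1(K[m-2])=D$.

Let us compute the target. The complex $\Hom_S(R_0,M)$ has cohomology $D$ in degree $0$, and $L[a-1]$ only contributes to degree $1-a$. The complex $\Hom_S(R_0,N[m-2])=K[m-2]\otimes_ZU$ has cohomology $D\otimes_ZU$ in degree $1$, and its remaining cohomology lies in degree $2-m$. The connecting map $D\to D\otimes_ZU$ is induced by $s_0\otimes c$. It is right $D$-linear and takes $1$ to $\pm1\otimes c$. Hence the target is $D\otimes_Z(U/Zc)$, and $u^*(z)=z\otimes u$.
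\end{proof}

\section{Existence of enhancements}\label{existence}

We can now list all enhancements of $\T(q,c)$.

\begin{theorem}\label{fibre}
Let $c\in U$ be non-zero. The DG-categories which enhance $\T(q,c)$ are, up to quasi-equivalence, the categories $\C(w,w',y)$ with $q(w',w)=c$. If $\Ext^{m-1}(D,\Omega^m)=0$, it suffices to take $y=0$.
\end{theorem}

\begin{proof}
These categories are enhancements by \eqref{forget}. Conversely, let $\C$ be an enhancement and let $X'$ be as in Lemma \ref{recognition}. By Proposition \ref{normal} we have $X'\cong(X,x(w,w',y))$ for some $w,w',y$, so $\C$ is quasi-equivalent to $\C(w,w',y)$. As a complex of $S$-modules, $X'$ is then quasi-isomorphic to $X_{s\otimes c'}$ with $c'=q(w',w)$. The last part of Lemma \ref{recognition} and Lemma \ref{visible} show that $Zc'=Zc$. We achieve $c'=c$ by rescaling $w'$ and $y$.
\end{proof}

Let $V$ be an affine scheme of finite type over $Z$. After introducing new variables for monomials, we can assume that $V\subset\mathbb A^n_Z$ is defined by polynomials $f_1,\dots,f_l$ of degree $\leq2$. Take $W=W'=Z^{n+1}$, with coordinates indexed by $0,\dots,n$, and choose bilinear forms $b_i$ such that $b_i((1,v),(1,v))=f_i(v)$ as polynomials in $v$. Define $U=Z^{1+n+l}$,
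\[q(w',w)=\bigl(w_0'w_0,\ (w_i'w_0-w_0'w_i)_{1\leq i\leq n},\ (b_i(w',w))_{1\leq i\leq l}\bigr),\]
and $c=(1,0,\dots,0)$. The solutions of $q(w',w)=c$ are precisely
\begin{equation}\label{solutions}
w=\lambda(1,v),\qquad w'=\lambda^{-1}(1,v),\qquad v\in V(Z),\quad\lambda\in Z^\times.
\end{equation}
We write $\T_V=\T(q,c)$, although this category depends on all the previous choices.

\begin{corollary}\label{points}
The triangulated category $\T_V$ has an enhancement if and only if $V(Z)\neq\varnothing$.
\end{corollary}

\begin{theorem}\label{undecidable}
Let $k=\mathbb F_p(t)$. There is an algorithm which takes a finite system of polynomial equations over $k$ to a finite list of matrices over $k$, defining a $k$-linear triangulated category $\T$ with the following properties.
\begin{enumerate}
\item $\T$ is finitely generated and $\T^*(Y,Y')$ is finite-dimensional over $k$ for all objects $Y,Y'$.
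\item $\T$ has an enhancement if and only if the system has a solution in $k$.
\end{enumerate}
Consequently, no algorithm decides which of these categories have an enhancement.
\end{theorem}

\begin{proof}
Take $D=Z=\mathbb F_p(t^{1/p})$, which is admissible by Proposition \ref{examples}(3), and use no markers. Transport the system along the field isomorphism $k\cong D$ with $t\mapsto t^{1/p}$, let $V$ be the resulting $D$-scheme, and put $\T=\T_V$. The category $S$, the complex $X$, and the components of $s\otimes c$ of arity $\leq14$ are finite-dimensional data over $k$. They are given by explicit formulas in the coefficients of the system, and they determine $\T$. Now (1) follows from Proposition \ref{glue} and (2) from Corollary \ref{points}. The solvability of polynomial equations over $\mathbb F_p(t)$ is undecidable, by Pheidas \cite{Phe91} for odd $p$ and by Videla \cite{Vid94} for $p=2$.
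\end{proof}

\begin{remark}
The category $\T(q,c)$ always has an $A_{m-2}$-enhancement, and $m$ can be as large as we like. In particular it has a universal Massey product and the three obstructions of \cite{Mur20} vanish, as they do for the examples of Rizzardo and Van den Bergh, see \cite[\S8]{Mur20}.
\end{remark}

\section{Counting enhancements}\label{counting}

In this section $D$ is the skew field of Proposition \ref{examples}(2), so $Z=k$. Let $V$ be an affine $k$-scheme of finite type. For $v\in V(k)$ we put
\[\C_v=\C((1,v),(1,v),0).\]
By Theorem \ref{fibre}, \eqref{solutions} and the rescaling in Proposition \ref{normal}, any enhancement of $\T=\T_V$ is quasi-equivalent to some $\C_v$. In order to distinguish these enhancements we must control the autoequivalences of $\T$, and this is the purpose of the markers.

Let $e_0,\dots,e_n$ be the standard basis of $W$, and recall that $\T(P_{00},P_{01})=D\otimes W$. We take as markers all representables $P_{ij}$, together with the cokernels of the morphisms
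\begin{equation}\label{frame}
u\colon P_{00}\longrightarrow P_{01},\qquad u\in\{e_0,\ \dots,\ e_n,\ e_0+\cdots+e_n\}.
\end{equation}
The endomorphism ring of each marker is a skew field, since a non-zero endomorphism lifts to an automorphism of its projective cover. Each marker has a non-zero morphism to or from another one.

\begin{lemma}\label{canonical}
Any exact autoequivalence $\Phi$ of $\T$ preserves $\B$ and takes $E$ to a shift of $E$.
\end{lemma}

\begin{proof}
Call an object $Y$ \emph{small} if $\T^*(Y_0,Y)$ is a noetherian graded left $\T^*(Y,Y)$-module for every object $Y_0$. The representables are small. Indeed, their graded endomorphism ring is $D$, and it suffices to test with $Y_0$ equal to $E$ or representable. We claim that all small objects lie in $\B$.

Let $Y$ be small and let $Y'\to Y\to Y''\to Y'[1]$ be the triangle of Proposition \ref{glue}(2). It is functorial in $Y$ because $\T^*(E,-)$ vanishes on $\B$. Put $P=P_{00}$ and consider the exact sequence
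\[\T^*(P,Y''[-1])\longrightarrow\T^*(P,Y')\longrightarrow\T^*(P,Y).\]
The first term is finite-dimensional over $\T(P,P)=D$, acting on the right. The image of the second map is a $\T^*(Y,Y)$-submodule, hence finitely generated. Therefore $\T^*(P,Y')$ is the sum of a finite-dimensional right $D$-subspace and a finitely generated left $\T^*(Y',Y')$-submodule.

Suppose $Y'\neq0$. Projecting onto a summand of $Y'$, we see that $\T^*(P,E)$ is the sum of a finite-dimensional right $D$-subspace and a finite-dimensional left $D$-subspace. The marker $P$ contributes a direct summand $D\otimes D$ to the bimodule $\T^*(P,E)$, so the same holds for $D\otimes D$. Thus
\[D\otimes D=I\otimes D+D\otimes I\]
for some finite-dimensional $k$-subspace $I\subset D$. This is absurd, since $D/I\otimes D/I\neq0$. The claim follows.

We have shown that $\B$ is generated by the small objects, so $\Phi$ preserves it. It then preserves the left orthogonal of $\B$, which consists of the finite sums of shifts of $E$. Finally, $\Phi E$ is indecomposable.
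\end{proof}

\begin{proposition}\label{rigid}
Let $\Phi$ be a $k$-linear exact autoequivalence of $\T$ with $\Phi E\cong E$. There are isomorphisms $\Phi P_{00}\cong P_{00}$ and $\Phi P_{01}\cong P_{01}$ under which $\Phi(u)=u$ for all $u\in W$.
\end{proposition}

\begin{proof}
Let $\mathscr X$ be the class of objects $Y\in\B$ with local endomorphism ring such that $\B(-,Y)$ is a direct summand of the restriction of $\T(-,E)$ to $\B$. By Lemma \ref{canonical}, $\Phi$ preserves $\mathscr X$.

The restriction of $\T(-,E)$ is a direct sum of copies of the functors $\B(-,Y_j[-d_j])$ and of a functor represented by a complex with cohomology in degrees $[2-m,0]$. If $Y\in\mathscr X$, then $\B(-,Y)$ is a summand of one of these terms, because it is finitely generated and has a local endomorphism ring. So either $Y\cong Y_j[-d_j]$ for some $j\geq1$, or $Y$ has cohomology in degrees $[2-m,0]$. We say that $Y$ has \emph{level} $j$ or $0$, respectively. Recall that $d_0=0$.

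Let $Y,Y'\in\mathscr X$ have levels $j,j'$, and suppose $\T(Y,Y'[i])\neq0$. Since $S$ has global dimension $\leq m+1$,
\[-m\leq i-(d_{j'}-d_j)\leq2m+1.\]
Hence $i$ determines $d_{j'}-d_j=4m(2^{j'}-2^j)$. If this number is non-zero, it determines $j$ and $j'$. Each marker has a non-zero morphism to or from another one, so $\Phi$ preserves the level of $Y_j[-d_j]$. Therefore $\Phi Y_j\cong Y_j$ for all $j\geq1$.

In particular $\Phi$ fixes all representables up to isomorphism. After choosing such isomorphisms it induces an automorphism $\theta$ of $S$, and it acts on $S$-modules by transport along $\theta$. For $u$ in \eqref{frame}, the cokernels of $u$ and $\theta(u)$ are then isomorphic. By uniqueness of minimal projective presentations, $\theta(u)=z_u\otimes u$ for some $z_u\in D^\times$. Additivity of $\theta$, applied to $e_0+\cdots+e_n$, shows that $z_u$ does not depend on $u$. We make it equal to $1$ by changing the isomorphism $\Phi P_{01}\cong P_{01}$, and we conclude by $k$-linearity.
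\end{proof}

\begin{theorem}\label{main}
Let $V$ be an affine scheme of finite type over a field $k$. There is a finitely generated $k$-linear triangulated category $\T_V$, of cardinality $\max(|k|,\aleph_0)$, such that $v\mapsto\C_v$ is a bijection
\[V(k)\cong\Enh(\T_V).\]
\end{theorem}

\begin{proof}
The category is generated by $E$ and the $P_{ij}$, and the cardinality is clear from its construction. We have already seen that the map is surjective.

Let us explain how to recover $v$ from $\C_v$. The complex $\C_v(P_{00},E)$ is a DG-bimodule over the endomorphism algebras of $E$ and $P_{00}$, and both have cohomology $D$ concentrated in degree $0$. So it defines an object of the derived category of $D^e$. This object has
\[H^0=D,\qquad H^{1-a}=\Omega^a\otimes W,\]
and no cohomology in between. By construction, the $k$-invariant linking these two bimodules is, up to sign,
\[\kappa_v=[\alpha]\otimes(1,v)\in\Ext^a(H^0,H^{1-a})=\Ext^a(D,\Omega^a)\otimes W.\]
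For $u\in W$, let $I_u\subset H^{1-a}$ be the image of
\[u^*\colon\T(P_{01},E[1-a])\longrightarrow\T(P_{00},E[1-a]).\]
This is the sub-bimodule $\Omega^a\otimes u$. Hence $\kappa_v$ comes from $\Ext^a(H^0,I_u)$ if and only if $(1,v)\in ku$.

Now suppose that $\C_v$ and $\C_{v'}$ are quasi-equivalent. A zig-zag of quasi-equivalences between them induces a $k$-linear exact autoequivalence $\Phi$ of $\T$. By Lemma \ref{canonical} we can assume that $\Phi E\cong E$, after composing with a shift. By Proposition \ref{rigid}, the zig-zag identifies the DG-bimodules $\C_v(P_{00},E)$ and $\C_{v'}(P_{00},E)$, up to automorphisms of the two copies of $D$, in a way which preserves each $I_u$. So it takes $\kappa_v$ to $\kappa_{v'}$, and the criterion above with $u=(1,v)$ gives $(1,v')\in k(1,v)$. Thus $v=v'$.
\end{proof}

\begin{corollary}
For any field $k$ and any integer $n\geq0$ there is a $k$-linear triangulated category with exactly $n$ enhancements up to quasi-equivalence.
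\end{corollary}

\begin{proof}
Take $V=\Spec k^n$.
\end{proof}

Uniqueness is as hard to decide as existence. Indeed, $\T_{V\sqcup\Spec k}$ always has an enhancement, and it has only one if and only if $V(k)=\varnothing$.

\section{The topological case}\label{top}

A \emph{topological enhancement}, or \emph{model}, of a small triangulated category $\T$ is a stable $\infty$-category whose homotopy category is equivalent to $\T$ as a triangulated category. It exists if and only if $\T$ is a full triangulated subcategory of the homotopy category of a stable model category.

If $\T$ is $\mathbb Q$-linear, the mapping spectra of any model are rational. Since $H\mathbb Q$ is an idempotent ring spectrum, such a model is $H\mathbb Q$-linear in a unique way, and $H\mathbb Q$-linear stable $\infty$-categories correspond to pre-triangulated DG-categories over $\mathbb Q$ \cite{Shi07,Coh13}. Hence, for $k=\mathbb Q$, the set $\Enh(\T)$ is also the set of equivalence classes of models of $\T$.

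\begin{theorem}\label{topological}
\begin{enumerate}
\item For any affine $\mathbb Q$-scheme $V$ of finite type there is a countable triangulated category whose models, up to equivalence, are in bijection with $V(\mathbb Q)$.
\item There is an explicit family of countable, finitely generated triangulated categories, indexed by finite systems of polynomial equations, such that no algorithm decides which members have a model.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is Theorem \ref{main} for $k=\mathbb Q$. For (2), take $k=\mathbb Q$ and $D=Z=F$ as in Proposition \ref{examples}(1). By Corollary \ref{points}, $\T_V$ has a model if and only if $V(F)\neq\varnothing$. The field $F$ is of the form $F_0(t)$ with $F_0$ formally real. Denef \cite{Den78} proved that, over such a field, the solvability of polynomial equations with coefficients in $\mathbb Z[t]$ is undecidable.
\end{proof}

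\section{An example with no finite obstruction}\label{example}

So far, the failure to have an enhancement has always occurred in arity $m$. We now use the same vector $w$ in infinitely many equations, of increasing arities. Any finite number of them can be solved, but not all at once.

\begin{theorem}\label{phantom}
Let $k$ be a countably infinite field. There is a countable $k$-linear triangulated category which has an $A_n$-enhancement for every $n$ but no enhancement. If $k=\mathbb Q$, it has no model.
\end{theorem}

\begin{proof}
Let $D$ be as in Proposition \ref{examples}(2), $a\geq15$, and $m_j=2a+j$ for $j\geq1$. Let $\lambda_1,\lambda_2,\dots$ be the non-zero linear forms on $W=k^2$. Every vector is annihilated by some $\lambda_j$, but any finite set of these forms has a common non-zero.

We modify the construction of Section \ref{bilinear} as follows. The category $\Gamma$ is now star-shaped. Its right modules are the families of cochain complexes $(C_j)_{j\geq1}$, with $C_j$ concentrated in degrees $0,\dots,m_j-1$, which share the term of degree $0$. We call $C_j$ the $j$-th \emph{leg}. The minimal projective resolution $Q$ of the simple module at the center has one representable term for each object. Let $Q^j\subset Q$ be the subcomplex of terms belonging to the center and the $j$-th leg. It is a finite resolution of a module.

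The category $\Theta$ has objects $0$, $1$ and $2_j$, $j\geq1$, all with endomorphism ring $k$. Its other non-zero morphism spaces are
\[\Theta(0,1)=W,\qquad\Theta(1,2_j)=\Theta(0,2_j)=k,\]
and the composite of $w\in W$ with $1\in\Theta(1,2_j)$ is $\lambda_j(w)$.

Define $S$, $M$ and $L$ by the same formulas as before. Let $K_j$ be the truncated bar complex with $m_j$ terms, regarded as a $\Gamma$-module supported on the center and the $j$-th leg. Put $N_j=K_j\otimes\Theta(-,2_j)$ and
\[X=M\oplus L[a-1]\oplus\bigoplus_{j\geq1}N_j[m_j-2].\]
We have $\Hom_\Gamma(Q,K_j)\cong K_j$, so \eqref{groups} and the proof of Proposition \ref{normal} apply to each triple $M,L,N_j$. We obtain cochains $s_j$ and $\beta_j$ with $ds_j+\beta_j\alpha=0$, where $\beta_j$ has arity $m_j-a$. The sum $x=\sum_js_j$ is well defined, since in each arity only finitely many terms are non-zero on each summand of $M$. It is a $2a$-twisting of $X$, and we put $\T=\T(X,x)$. This category is countable.

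Given $n\geq2a$, choose $w\in W$ with $\lambda_j(w)\neq0$ whenever $m_j\leq n$. Then
\[x+\alpha\otimes w+\sum_{m_j\leq n}\lambda_j(w)^{-1}\beta_j\]
is an $n$-twisting which agrees with $x$ in arities $\leq14$. By Proposition \ref{glue}, $\T$ has an $A_{n-1}$-enhancement.

In order to see that $\T$ has no enhancement, consider the $S$-modules $R^j=D\otimes Q^j\otimes\Theta(-,0)$, which belong to $\B$. The derived morphisms from $R^j$ to $L[a-1]$, and to $N_l[m_l-2]$ for $l\neq j$, are concentrated in degrees $1-a$ and $2-m_l$, respectively. As in the proof of Lemma \ref{visible}, the group $\Ext^0_S(R^j,X_x)$ is therefore the kernel of a connecting map $D\to D$, which is $\pm\mathrm{id}$. So
\begin{equation}\label{vanishing}
\Ext^0_S(R^j,X_x)=0\qquad\text{for all }j.
\end{equation}

Suppose that $\T$ has an enhancement and let $X'$ be as in Lemma \ref{recognition}. The $k$-invariant of $X'$ linking $M$ and $L$ is $[\alpha]\otimes w$ for some $w\in W$. Choose $j$ with $\lambda_j(w)=0$. There are no morphisms of any degree between $N_l$ and $N_{l'}$ in the derived category of $\Lambda$ when $l\neq l'$, because $\Theta(2_l,2_{l'})=0$. Hence we can truncate $X'$ below degree $2-m_j$ and then divide out the layers $N_l$, $l<j$. The result is a complex $X''$ with cohomology modules $M$, $L$ and $N_j$. Since $R^j$ is perfect and the discarded layers only contribute to degrees $<-1$,
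\[\Ext^0_S(R^j,X')\cong\Ext^0_S(R^j,X'').\]
By Proposition \ref{normal}, $X''$ is represented by a twisting
\[\alpha\otimes w+w'\beta_j+w'\lambda_j(w)s_j\]
with $w'\in k$. The last term is zero, so this twisting has no component of arity $0$. Thus $M$ is a direct summand of $X''$ in the derived category of $S$, and $\Ext^0_S(R^j,X'')$ contains $\Ext^0_S(R^j,M)=D\neq0$. This contradicts \eqref{vanishing} and the last part of Lemma \ref{recognition}. The claim for $k=\mathbb Q$ follows from Section \ref{top}.
\end{proof}

\end{document}
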